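\documentclass[reqno]{amsart}

\usepackage{amsmath, amssymb, amsfonts, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\pa{\partial}
\def\cc{\mathbf c}
\def\diam{\mathop{\mathrm{diam}}\nolimits}

\begin{document}

\title[On the central charge of the Ising model in a magnetic field]{On the central charge of the planar Ising model\\ in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zamolodchikov's $c$-theorem predicts that a massive perturbation of a conformally invariant planar model keeps an exact record of the central charge. We prove the resulting sum rule for the critical Ising model on $\Z^2$ in a magnetic field $H$, a lattice model with no known exact solution: $H^2\sum_x|x|^2\langle\sigma_0;\sigma_x\rangle_H\to 32/(675\pi)$ as $H\downarrow0$. We also show that the free energy in a slowly varying field contains the Liouville action with Polyakov's coefficient. The main step is to carry the null-vector equation over to the massive theory in infinite volume. A companion identity for Brownian loops gives Cardy's ratio $4\pi/5$ between the mean area and the mean squared radius of gyration of SLE(8/3) loops.
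\end{abstract}

\maketitle

\section{Introduction}

The planar Ising model at the critical temperature has a conformally invariant scaling limit: its spin correlations converge~\cite{CHI} to those of the conformal field theory with central charge $\cc=\frac12$, see~\cite{BPZ}. A magnetic field destroys this symmetry. If the field tends to zero together with the mesh size at the right speed, one obtains a \emph{massive} field theory. It was constructed by Camia, Garban and Newman~\cite{CGN2}, and Camia, Jiang and Newman~\cite{CJN} proved that it has a mass gap. No exact solution of the lattice model is known at a nonzero real field.

Makarov and Smirnov~\cite{MS} proposed to study massive limits with the tools that had worked at criticality, and divided this task into three problems. The first two concern the convergence of observables and of interfaces. Chelkak and Wan~\cite{CW} gave a complete treatment for the loop-erased random walk and named the near-critical Ising model as the next target. Interfaces of that model have since been studied under magnetic~\cite{Papon} and thermal~\cite{Feng,OpenAI} perturbations; see also~\cite{GK}. The third problem asks what one can learn about the massive field theories themselves.

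The best known general prediction about these theories is the $c$-theorem of Zamolodchikov~\cite{Zam86}. In the integrated form due to Cardy~\cite{Cardy88} it reads as follows. Perturb a conformal theory by $\lambda\int\mathcal O\,dA$, where the field $\mathcal O$ has dimension $2-y$ and $dA$ is the area measure. If the perturbed theory is massive, then
\begin{equation}\label{eq:sumrule}
3\pi y^2\lambda^2\int_\C|x|^2\,\langle\mathcal O(0);\mathcal O(x)\rangle_\lambda\,dA(x)\ =\ \cc ,
\end{equation}
where the semicolon denotes the covariance. The integral comes from distances comparable to the correlation length, where the perturbation is not small.

We prove~\eqref{eq:sumrule} for the magnetic perturbation of the Ising model. Let $\langle\,\cdot\,\rangle_H$ be the infinite-volume measure on $\Z^2$ with formal weight $\exp(\beta_c\sum_{x\sim x'}\sigma_x\sigma_{x'}+H\sum_x\sigma_x)$, where $\beta_c=\frac12\log(1+\sqrt2)$.

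\begin{theorem}\label{thm:main}
For the critical Ising model on $\Z^2$ one has
\begin{equation}\label{eq:main}
\lim_{H\downarrow0}\ H^2\sum_{x\in\Z^2}|x|^2\,\langle\sigma_0;\sigma_x\rangle_H\ =\ \frac{32}{675\,\pi}\,.
\end{equation}
Moreover, the second-moment correlation length $\xi(H)$ satisfies
\[
\lim_{H\downarrow0}\ H\,\langle\sigma_0\rangle_H\,\xi(H)^2\ =\ \frac{8}{45\,\pi}\,,\qquad\text{where}\quad \xi(H)^2:=\frac{\sum_x|x|^2\langle\sigma_0;\sigma_x\rangle_H}{4\sum_x\langle\sigma_0;\sigma_x\rangle_H}\,.
\]
\end{theorem}

\begin{remark}
(i) The spin has dimension $\frac18$, so $y=\frac{15}8$ and~\eqref{eq:main} is exactly~\eqref{eq:sumrule} with $\cc=\frac12$. Restricting the integral to $|x|>r$ gives a monotone function of $r$, which in the scaling limit goes from $\frac12$ at $r=0$ to $0$ at $r=\infty$.

\smallskip

\noindent (ii) The scaling limit is predicted to be integrable, with eight particles whose masses are governed by the root system $E_8$, see~\cite{Zam89}. We neither use nor prove this prediction. We also do not treat simultaneous thermal and magnetic perturbations.
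\end{remark}

The same constant controls the response to a non-constant field. Let $\mathcal C>0$ be defined by $\langle\sigma_0\sigma_x\rangle_0\sim\mathcal C^2|x|^{-1/4}$ as $|x|\to\infty$. On the grid $\delta\Z^2$ set
\[
\Phi^\delta(h)\ :=\ \mathcal C^{-1}\delta^{15/8}\sum\nolimits_{x\in\delta\Z^2}h(x)\sigma_x ,
\]
and let $\langle\,\cdot\,\rangle^\delta_h$ denote the critical model with the field term $\Phi^\delta(h)$.

\begin{theorem}\label{thm:polyakov}
There is a constant $M>0$ with the following property. Let $\varphi\in C_0^\infty(\C)$ be real and $h(x):=\exp(\frac{15}8\varphi(x/R))$. Then, as $R\to\infty$,
\[
\lim_{\delta\to0}\log\bigl\langle e^{\Phi^\delta(h-1)}\bigr\rangle^\delta_1\ =\ \frac{15M}{16}R^2\!\int_\C(e^{2\varphi}-1)\,dA\ -\ \frac1{48\pi}\int_\C|\nabla\varphi|^2dA\ +\ o(1).
\]
\end{theorem}

The second term is the Liouville action with the coefficient $\cc/(24\pi)$ of Polyakov's anomaly formula~\cite{Polyakov}. In physics its appearance in a massive theory is known as anomaly matching, see~\cite{Komargodski}. Let us compare these statements with earlier work.
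\begin{itemize}
\item The identity~\eqref{eq:sumrule} is derived in~\cite{Zam86,Cardy88} under the assumption that the massive theory has a local conserved stress tensor. Delfino and Mussardo~\cite{DM} used it to test the conjectural $E_8$ form factors numerically.
\item For free theories, including the thermal perturbation of the Ising model, \eqref{eq:sumrule} reduces to an explicit integral~\cite{Cardy88}. We do not know of an earlier proof for a lattice model without an exact solution.
\item For the Ising model in a field, the magnetization is known to be of order $H^{1/15}$, see~\cite{CGN0}, and the mass gap of order $H^{8/15}$, see~\cite{CJN,KR}. These results give the order of magnitude of the sum in~\eqref{eq:main}, and we rely on~\cite{CJN} below.
\end{itemize}

The sum rule also has a version for random curves. The density of the massive loop-erased random walk with respect to the critical one is governed by random walk loops penalized by their duration; cf.~\cite{CW}. One can penalize loops by other quantities as well. Suppose that almost every unrooted Brownian loop $\ell$ carries a finite nonzero measure $\nu_\ell$, which depends measurably on $\ell$ and is supported on the filled loop. Call this family \emph{$d$-covariant} if
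\[
\nu_{\phi(\ell)}\ =\ \phi_*\bigl(|\phi'|^d\,\nu_\ell\bigr)
\]
for each M\"obius map $\phi$ whose pole lies outside the filled loop. The occupation measure is $2$-covariant. The outer boundary of $\ell$ is an SLE(8/3) loop, and its Minkowski content measure is $\frac43$-covariant; see~\cite{Werner,LR,Zhan}. Let $V(\nu)$ be the variance of the probability measure $\nu/\nu(\C)$, that is, the squared radius of gyration.

\begin{theorem}\label{thm:loops}
Let $\ell$ be a planar Brownian bridge from $0$ to $0$ of duration one. For each $d$-covariant family with $d>0$, one has $\E[V(\nu_\ell)]=1/(3d)$. In particular, the outer boundary of $\ell$ has mean squared radius of gyration $\frac14$.
\end{theorem}

The mean area of the filled bridge is $\pi/5$, see~\cite{GT}. The ratio of the two means is therefore $4\pi/5$, the value that Cardy~\cite{Cardy94} derived from the $c$-theorem for self-avoiding polygons. (Their convergence to SLE(8/3) loops is a separate conjecture.) The variance of the occupation measure appears as the coefficient of the Liouville action in~\cite{APPS,PPS}.

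We now describe the proof of Theorem~\ref{thm:main}. The critical spin correlations satisfy a second-order null-vector equation, the one associated with SLE(16/3). In~\cite{CW} the driving term of the massive curve is found by applying It\^o's formula to a massive observable. We use no curves, but in a similar way we apply the null-vector operator to the magnetization $W_h(z)$ in a variable field $h$. The result is an exact equation in which every term but one depends on $h$ only near $z$, up to exponentially small errors. The remaining term, which plays the role of the stress tensor, must then be local too. This forces an infinite family of Ward identities. Once the equation is linearized at $h=1$, two of these identities eliminate all the unknowns except the second moment.

Section~\ref{sect:prelim} collects the known results that we use and proves a locality estimate. In Section~\ref{sect:conv} we construct the massive correlation functions and study their dependence on the field. Section~\ref{sect:cont} contains the exact identities and ends with the proofs of the three theorems.

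\section{Preliminaries}\label{sect:prelim}

\subsection{The discrete model and a priori estimates}
For $z\in\C$, let $\sigma_z$ be the spin at the vertex of $\delta\Z^2$ nearest to $z$. For a bounded function $h\ge0$, the measure $\langle\,\cdot\,\rangle^\delta_h$ is the limit of the finite-volume measures with plus boundary conditions. Set $\mathcal C_\delta:=\mathcal C\delta^{1/8}$ and
\[
W^\delta_h(z):=\frac{\langle\sigma_z\rangle^\delta_h}{\mathcal C_\delta}\,,\qquad U^\delta_h(z,x):=\frac{\langle\sigma_z\sigma_x\rangle^\delta_h}{\mathcal C_\delta^2}\,,\qquad C^\delta_h(z,x):=\frac{\langle\sigma_z;\sigma_x\rangle^\delta_h}{\mathcal C_\delta^2}\,.
\]
If $g$ has compact support, or if the volume is finite, then
\begin{equation}\label{eq:deriv}
\frac{d}{ds}W^\delta_{h+sg}(z)\Big|_{s=0}\ =\ \delta^2\sum\nolimits_{x\in\delta\Z^2}C^\delta_h(z,x)g(x).
\end{equation}
Throughout, $\|\cdot\|$ is the supremum norm and $\pa=\frac12(\pa_1-i\pa_2)$. The letters $K$ and $\alpha$ denote positive constants that may change from line to line and do not depend on $\delta$. We use the following facts.
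\begin{itemize}
\item \emph{Correlation inequalities.} For $h\ge0$, the functions $W_h^\delta$ and $U_h^\delta$ are nondecreasing in $h$ (Griffiths), while $C_h^\delta$ is nonnegative and nonincreasing in $h$ (the GHS inequality~\cite{GHS}). Imposing plus boundary conditions is a limiting case of increasing $h$. At $h=0$, a multi-spin correlation is at most the sum, over pairings, of the products of two-point functions~\cite{Newman}.
\item \emph{The Lee--Yang theorem}~\cite{LY}. In finite volume, the partition function does not vanish if all the fields have positive real parts.
\item \emph{Exponential decay}~\cite[Theorem~1]{CJN}. Given $t_2>0$, for all constant fields $t\in[0,t_2]$ and all small enough $\delta$,
\begin{equation}\label{eq:CJN}
C^\delta_t(z,x)\ \le\ K(|z-x|+\delta)^{-1/4}\exp\bigl(-\alpha t^{8/15}|z-x|\bigr).
\end{equation}
The case $t=0$ is classical, as is the fact that $W_0^\delta=0$; see~\cite{MW}.
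\end{itemize}
By the GHS inequality, the bound~\eqref{eq:CJN} also holds for every field $h\ge t$, both in the plane and in finite volume with plus boundary conditions.

\begin{lemma}\label{lem:local}
Let $h$ take values in $[t_1,t_2]\subset(0,\infty)$ and let $R\ge1$. With constants depending only on $t_1$ and $t_2$, the following holds.

\noindent (i) One has $0\le W_h^\delta\le K$.

\noindent (ii) If $0\le\tilde h\le h$ and $\tilde h=h$ on $B(z,R)$, then $0\le W_h^\delta(z)-W^\delta_{\tilde h}(z)\le KR^{-1/8}$.

\noindent (iii) If $t_1\le \tilde h\le t_2$ and $\tilde h=h$ on $B(z,R)$, then $|W_h^\delta(z)-W^\delta_{\tilde h}(z)|\le Ke^{-\alpha R}$.
\end{lemma}

\begin{proof}
In finite volume, integrate~\eqref{eq:deriv} along the fields $\tilde h+s(h-\tilde h)$, $s\in[0,1]$, and then let the volume grow. In case (iii) these fields are at least $t_1$, and~\eqref{eq:CJN} gives the claim. In case (ii) they are at least $st_1$, and
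\[
\int_0^1 r^{-1/4}\exp\bigl(-\alpha(st_1)^{8/15}r\bigr)ds\ \le\ Kr^{-1/4}(1+r)^{-15/8}.
\]
The integral of the right-hand side over $\{r=|x-z|\ge R\}$ is $O(R^{-1/8})$. Taking $\tilde h=0$ and integrating over the whole plane gives (i).
\end{proof}

\subsection{Critical correlations and the null-vector equation}
Write $x_{ij}:=x_i-x_j$, and call $\mu\in\{\pm1\}^n$ \emph{neutral} if $\sum_j\mu_j=0$. As $\delta\to0$, locally uniformly on distinct points, $\mathcal C_\delta^{-n}\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle_0^\delta$ converges to
\begin{equation}\label{eq:Sn}
S_n(x_1,\dots,x_n):=\biggl[2^{-n/2}\!\!\sum_{\mu\ \mathrm{neutral}}\!\!E_\mu\biggr]^{1/2},\qquad E_\mu:=\prod_{i<j}|x_{ij}|^{\mu_i\mu_j/2};
\end{equation}
see~\cite{Palmer,Dubedat,CHI}. In particular, $S_n=0$ for odd $n$ and $S_2=|x_{12}|^{-1/4}$. We also need the model with $h=0$ in a disc $B(z,\rho)$ with plus boundary conditions. By~\cite{CHI}, if $r=|x-z|\le\rho/2$, its normalized one- and two-point functions converge to
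\begin{equation}\label{eq:disc}
W_0^+(x)=\frac{2^{1/4}}{(\rho-r^2/\rho)^{1/8}}\,,\qquad U_0^+(z,x)=r^{-1/4}\frac{(1+r/\rho)^{1/2}}{(1-r^2/\rho^2)^{1/8}}\,.
\end{equation}

The next equation goes back to~\cite{BPZ}. For completeness we check it directly from~\eqref{eq:Sn}. The identity $\mathcal K\psi=3A\psi$ in the proof is the level-one Knizhnik--Zamolodchikov equation~\cite{KZ}.

\begin{lemma}\label{lem:BPZ}
At distinct points, one has
\begin{equation}\label{eq:BPZ}
\frac43\,\pa_{x_1}^2S_n\ =\ \sum_{j=2}^n\biggl[\frac{1}{16\,x_{1j}^2}+\frac{\pa_{x_j}}{x_{1j}}\biggr]S_n .
\end{equation}
\end{lemma}

\begin{proof}
Let $n$ be even, $A_\mu:=\sum_{j\ge2}\mu_1\mu_j/x_{1j}$ and $B_\mu:=\sum_{j\ge2}\mu_1\mu_j/x_{1j}^2$. Then
\[
\pa_{x_1}E_\mu=\tfrac14A_\mu E_\mu,\qquad \sum\nolimits_{j\ge2}x_{1j}^{-1}\pa_{x_j}E_\mu=\tfrac18\Bigl(A_\mu^2-2B_\mu-\sum\nolimits_{j\ge2}x_{1j}^{-2}\Bigr)E_\mu .
\]
Denote by $[\,\cdot\,]$ the average over neutral $\mu$ with weights $E_\mu$. After division by $S_n$, the two sides of~\eqref{eq:BPZ} equal $\frac1{24}[A^2]-\frac16[B]-\frac1{48}[A]^2$ and $\frac1{16}[A^2]-\frac18[B]$. We therefore have to show that $[A^2]+[A]^2+2[B]=0$, that is,
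\[
\sum\nolimits_{\mu,\mu'}E_\mu E_{\mu'}\bigl((A_\mu+A_{\mu'})^2+2B_\mu+2B_{\mu'}\bigr)=0 .
\]
By symmetry we may assume that $\mu_1=\mu'_1$. Fix the set $I:=\{j:\mu_j=\mu'_j\}$ and the values of $\mu$ outside $I$. The restriction $a:=\mu|_I$ is neutral, and it suffices to prove that
\begin{equation}\label{eq:su2}
\sum\nolimits_{a\ \mathrm{neutral}}\ (A_a^2+B_a)\prod\nolimits_{i<j}|x_{ij}|^{1+a_ia_j}\ =\ 0,
\end{equation}
where from now on all the indices run over $I$.

Let $|I|=2m$. Consider the determinant whose $i$-th row is
\[
(p_i,\ p_ix_i,\ \dots,\ p_ix_i^{m-1},\ q_i,\ q_ix_i,\ \dots,\ q_ix_i^{m-1}).
\]
It is an $SL_2$-invariant multilinear form in the vectors $(p_i,q_i)$, so its coefficients form an invariant vector $\psi\in(\C^2)^{\otimes I}$. The coordinate $\psi_a$ vanishes unless $a$ is neutral. In that case it is, up to sign, the product of the Vandermonde determinants of $\{x_i:a_i=1\}$ and $\{x_i:a_i=-1\}$, so $|\psi_a|^2$ is the weight in~\eqref{eq:su2}. We regard $A$ and $B$ as diagonal operators and write $\{O\}:=\sum_a\overline{\psi_a}(O\psi)_a$.

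Let $P_{jk}$ exchange two tensor factors. Then $\Gamma_{jk}:=2P_{jk}-1$ is the scalar product of the Pauli matrices at $j$ and at $k$, and the invariance of $\psi$ gives $\{\Gamma_{jk}\}=3\{a_ja_k\}$. Exchanging two rows of the determinant shows that $(P_{1j}\psi)_a$ is $-\psi_a$ with $x_1$ and $x_j$ exchanged. Differentiate at $z=x_1$ the partial fraction expansion of
\[
\prod\nolimits_{i\ne1:\,a_i=a_1}(z-x_i)\Big/\prod\nolimits_{j:\,a_j=-a_1}(z-x_j).
\]
This gives $\sum_{j:a_j=-a_1}(P_{1j}\psi)_a/x_{1j}=A_a\psi_a$, and hence
\[
\mathcal K\psi=3A\psi,\qquad\text{where}\quad\mathcal K:=\sum\nolimits_{j\ne1}\Gamma_{1j}/x_{1j}.
\]
We differentiate this identity in $x_1$, using $\pa_{x_1}\psi=\frac12(A+\sum_{j\ne1}x_{1j}^{-1})\psi$, and get
\[
\tfrac13\mathcal K^2\psi-2\sum\nolimits_{j\ne1}x_{1j}^{-2}\,\Gamma_{1j}\psi\ =\ 3A^2\psi-6B\psi .
\]
Therefore $\{\mathcal K^2\}=9\{A^2\}$. On the other hand, $\Gamma_{1j}^2=3-2\Gamma_{1j}$ and $\Gamma_{1j}\Gamma_{1k}+\Gamma_{1k}\Gamma_{1j}=2\Gamma_{jk}$ for $j\ne k$, so that $\{\mathcal K^2\}=3\{A^2\}-6\{B\}$. Comparing the two expressions yields~\eqref{eq:su2}.
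\end{proof}

\section{Convergence of massive correlation functions}\label{sect:conv}

\subsection{Compactly supported fields}
Let $h\ge0$ be continuous with compact support, and set $S_0:=1$. Define
\[
Y_k(z_1,\dots,z_k;h):=\sum_{n\ge0}\frac1{n!}\int_{\C^n}S_{k+n}(z_1,\dots,z_k,x_1,\dots,x_n)\prod_{j=1}^nh(x_j)dA(x_j).
\]
By the pairing inequality, this series and its lattice counterpart are dominated by the corresponding series for a Gaussian field with covariance $K|x-x'|^{-1/4}$. Thus the series converges, and for $k\le3$,
\begin{equation}\label{eq:Ybound}
0\ \le\ Y_k\ \le\ K\Bigl(1+\sum\nolimits_{i<j}|z_i-z_j|^{-1/4}\Bigr),
\end{equation}
where $K$ depends only on $\|h\|$ and on a disc containing the support of $h$. By dominated convergence, $W_h^\delta$, $U_h^\delta$ and $C_h^\delta$ converge at distinct points to
\[
W_h:=Y_1/Y_0,\qquad U_h:=Y_2/Y_0,\qquad C_h(z,x):=U_h(z,x)-W_h(z)W_h(x).
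\]
These functions inherit the monotonicity in $h$ and the bound $C_h(z,x)\le K|z-x|^{-1/4}$. If $h\not\equiv0$, then $W_h>0$ everywhere.

\begin{lemma}\label{lem:short}
Uniformly over compactly supported fields $0\le h\le2$, one has
\[
\bigl|U_h(z,x)-|z-x|^{-1/4}\bigr|\ \le\ K|z-x|^{1/4}\qquad\text{for}\ \ |z-x|\le2 .
\]
\end{lemma}

\begin{proof}
Since $U_h\le K|z-x|^{-1/4}+K$, we may assume that $r:=|z-x|\le\frac14$. Monotonicity gives $U_h\ge U_0=r^{-1/4}$. For the upper bound we work on the lattice and impose plus boundary conditions outside $B(z,\rho)$, where $\rho:=r^{1/2}$. This can only increase $U_h$. By the GHS inequality, \eqref{eq:deriv} and~\eqref{eq:CJN}, in this disc $C_h^+\le C_0^+$ and $W_h^+\le W_0^++K\rho^{7/4}$. Hence
\[
U_h(z,x)\ \le\ U_0^+(z,x)+K\rho^{7/4}\bigl(W_0^+(z)+W_0^+(x)+\rho^{7/4}\bigr).
\]
Letting $\delta\to0$ and using~\eqref{eq:disc}, we get $U_h\le r^{-1/4}+K(r^{3/4}\rho^{-1}+\rho^{13/8})$.
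\end{proof}

We will use Lemma~\ref{lem:short} in the following form. Let $r\le1$ and let $k_1,k_2$ be supported in the annulus $\{r/2\le|x-z|\le2r\}$. Assume that $\|k_1\|\le r^{-2}$, that $\|k_2\|\le r^{-1}$, and that $k_1$ has mean zero on each circle centered at $z$. Then
\begin{equation}\label{eq:cancel}
\biggl|\int(k_1+k_2)(x)\,U_h(z,x)\,dA(x)\biggr|\ \le\ Kr^{1/4}.
\end{equation}

\subsection{The infinite-volume limit}
Fix a smooth radial function $\omega$, nonincreasing in $|x|$, which equals $1$ on $B(0,1)$ and vanishes outside $B(0,2)$. For $r\in2^{\Z}$ put
\[
\theta_r(x):=\omega(x/r)-\omega(2x/r),\qquad k_r(x):=\theta_r(x)/x^2 .
\]
Then $\sum_r\theta_r=1$ on $\C\smallsetminus\{0\}$. All the sums over $r$ below run over powers of two.

Let $h$ be continuous with $0<\inf h\le\sup h<\infty$, and put $h_R:=h\,\omega(\cdot/R)$. We define $W_h$ and $U_h$ as the increasing limits of $W_{h_R}$ and $U_{h_R}$ as $R\to\infty$, and $C_h$ by the same formula as above. Lemma~\ref{lem:local}(ii) shows that
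\begin{equation}\label{eq:Wconv}
W_h^\delta(z)\ \to\ W_h(z)\quad\text{as}\ \ \delta\to0 .
\end{equation}
In particular, Lemma~\ref{lem:local} holds for $W_h$. If $h\le2$, then~\eqref{eq:cancel} holds too.

By monotonicity, the limits do not depend on the center of the cutoff. They are therefore covariant under translations and rotations, and
\begin{equation}\label{eq:scaling}
W_{\lambda^{15/8}h(\lambda\,\cdot)}(z)\ =\ \lambda^{1/8}W_h(\lambda z),\qquad\lambda>0 .
\end{equation}
For the constant field $h=1$ we write
\[
W_1=:M>0,\qquad C_1(z,x)=:u(z-x),\qquad\chi_0:=\int u\,dA,\qquad\chi_2:=\int|x|^2u\,dA .
\]
The function $u$ is radial. Our goal is to compute $\chi_2$.

\begin{proposition}\label{prop:analytic}
For each $z$, the map $g\mapsto W_{1+g}(z)$ extends to complex continuous compactly supported functions with $\|g\|<\frac12$. The extension is holomorphic on each finite-dimensional subspace and is bounded by a constant $K$. Denote its first two derivatives at $h=1+g$ by $W'_h[\,\cdot\,](z)$ and $W''_h[\,\cdot\,,\cdot\,](z)$. If $g$ is real and $k$ is continuous with compact support, then
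\begin{equation}\label{eq:Wprime}
W'_h[k](z)\ =\ \int C_h(z,x)k(x)\,dA(x)\ =\ \lim_{\delta\to0}\ \delta^2\sum\nolimits_xC_h^\delta(z,x)k(x).
\end{equation}
\end{proposition}

\begin{proof}
Work on the lattice in finite volume, with complex fields of positive real part. Let $Z_\pm$ be the contributions of $\sigma_z=\pm1$ to the partition function. By the Lee--Yang theorem, $Z_+e^\eta+Z_-e^{-\eta}\ne0$ whenever $\mathrm{Re}\,\eta\ge0$. Hence $|Z_-|\le|Z_+|$, which means that $\langle\sigma_z\rangle$ has nonnegative real part.

For $\|g\|=1$, the function $s\mapsto W^\delta_{1+sg}(z)$ is thus holomorphic in the unit disc, has nonnegative real part, and is real at $s=0$. So it is bounded by $3W_1^\delta(z)$ for $|s|\le\frac12$. By Vitali's theorem and~\eqref{eq:Wconv}, it converges together with its derivatives when the volume grows and then $\delta\to0$. The same applies with several complex parameters.

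To prove~\eqref{eq:Wprime}, assume that $k\ge0$. For large $R$, the functions $s\mapsto W_{h_R+sk}(z)$ and $s\mapsto W^\delta_{h+sk}(z)$ are concave near $0$ by the GHS inequality. They converge to the differentiable function $W_{h+sk}(z)$, so their derivatives converge too.
\end{proof}

It follows from~\eqref{eq:Wprime} and~\eqref{eq:CJN} that, for these real fields and almost all $x$,
\begin{equation}\label{eq:decay}
0\ \le\ C_h(z,x)\ \le\ K|z-x|^{-1/4}e^{-\alpha|z-x|}.
\end{equation}
We omit the subscript when $h=1$; for instance, $W'[g]=u*g$. The function $W''[g_1,g_2]$ is continuous in $z$ by translation covariance. The expression $\int g_3W''[g_1,g_2]\,dA$ is symmetric in $g_1,g_2,g_3$, being a limit of third cumulants.

\subsection{Locality of derivatives}
We pass from estimates for real fields to estimates for derivatives by interpolation, an idea that goes back to Lebowitz and Penrose~\cite{LP}. Let $F$ be holomorphic in the disc $\{|s|<s_0\}$. Suppose that $|F|\le B$ in the disc and $|F|\le A\le B$ on its real diameter. By the two-constants theorem in each half-disc, there is an absolute constant $\epsilon_0>0$ such that
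\begin{equation}\label{eq:twoconst}
|F(s)|\ \le\ A^{17/18}B^{1/18}\qquad\text{for}\ \ |s|\le\epsilon_0s_0 .
\end{equation}
Cauchy's formula then bounds the derivatives of $F$ at $0$. The exponent is chosen so that $A=r^{1/4}$ and $B=r^{-2}$ give $r^{1/8}$.

\begin{lemma}\label{lem:deriv}
Let $g$ and $k$ be continuous with compact support.

\noindent (i) If $h,\tilde h$ are real, differ from $1$ on a compact set by at most $\frac14$, and agree on $B(z,R)$, then $|W'_h[k](z)-W'_{\tilde h}[k](z)|\le K\|k\|e^{-\alpha R}$.

\noindent (ii) If $g$ vanishes on $B(z,R)$, then $|W''[g,k](z)|\le K\|g\|\,\|k\|\,e^{-\alpha R}$.

\noindent (iii) If $g$ is smooth and $r\le1$, then $|W''[g,k_r](0)|\le K\|g\|_{C^1}\,r^{1/8}$.
\end{lemma}

\begin{proof}
By linearity we may take $g$ real and of norm one, and likewise $k$ in (i) and (ii). For (i), apply~\eqref{eq:twoconst} and Lemma~\ref{lem:local}(iii) to $W_{h+sk}(z)-W_{\tilde h+sk}(z)$. For (ii), apply~\eqref{eq:twoconst} and (i) to $W'_{1+sg}[k](z)-W'[k](z)$. For (iii), consider
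\[
F(s):=W'_{1+sg}[k_r](0)+W_{1+sg}(0)\int k_rW_{1+sg}\,dA .
\]
For complex $|s|<\frac14$ this is $O(r^{-2})$. For real $s$ it equals $\int k_rU_{1+sg}(0,\cdot)dA$, which is $O(r^{1/4})$ by~\eqref{eq:cancel}. Therefore
\[
F'(0)\ =\ W''[g,k_r](0)+M\int k_r\,(u*g)\,dA\ =\ O(r^{1/8}).
\]
The last integral is $O(r)$, because $\int k_r\,dA=0$ and $u*g$ is Lipschitz.
\end{proof}

By (ii) and a partition of unity, $W''[\,\cdot\,,\cdot\,]$ extends to continuous arguments of polynomial growth. By~\eqref{eq:decay}, so does $W'[\,\cdot\,]$.

\section{Identities and computations in continuum}\label{sect:cont}

\subsection{The null-vector equation in a magnetic field}
For a holomorphic function $v$ and a smooth field $h$, set
\[
\mathcal D_vh:=v\,\pa h+\tfrac{15}{16}v'h,\qquad D_zh(x):=\frac{\pa h(x)}{x-z}-\frac{15}{16}\cdot\frac{h(x)}{(x-z)^2}\,.
\]
Thus $D_z=\mathcal D_v$ for $v(x)=1/(x-z)$. It is the transpose of the operator in brackets in~\eqref{eq:BPZ}. Define
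\[
J_r(h;z):=\int\theta_r(x-z)\,D_zh(x)\,U_h(z,x)\,dA(x).
\]
If $0\le h\le2$, then~\eqref{eq:cancel} gives
\begin{equation}\label{eq:Jsmall}
|J_r(h;z)|\ \le\ K(1+\|\nabla h\|)\,r^{1/4}\qquad\text{for}\ \ r\le1 .
\end{equation}

\begin{proposition}\label{prop:finite}
Let $h\in C_0^\infty(\C)$ and $0\le h\le2$. Then, in the sense of distributions,
\begin{equation}\label{eq:mBPZ}
\frac43\,\pa^2W_h(z)\ =\ \sum\nolimits_rJ_r(h;z).
\end{equation}
\end{proposition}

\begin{proof}
For dyadic $\varepsilon$, let $\vartheta_\varepsilon:=\sum_{r\ge\varepsilon}\theta_r$ and $h^{z,\varepsilon}(x):=h(x)\vartheta_\varepsilon(x-z)$. This field vanishes near $z$. Given $f\in C_0^\infty(\C)$, we test the equation~\eqref{eq:BPZ} for $S_{n+1}(z,x_1,\dots,x_n)$ against $f(z)\prod_jh^{z,\varepsilon}(x_j)$.

The diagonals $x_i=x_j$ do not contribute. Indeed, the equation is of first order in these variables, so cutting out $\eta$-neighborhoods of the diagonals produces an error $O(\eta^{-1}\eta^{7/4})$ by the pairing inequality. Write $a:=\pa_zh^{z,\varepsilon}$ and $b:=\pa_z^2h^{z,\varepsilon}$. Summing over $n$, we obtain
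\begin{multline*}
\frac43\int\biggl[\pa^2f\cdot Y_1+2\,\pa f\int aY_2+f\int bY_2+f\iint(a\otimes a)Y_3\biggr]dA(z)\\
=\ \int f\biggl[\int(D_zh^{z,\varepsilon})Y_2\biggr]dA(z).
\end{multline*}
Here each $Y_k$ is taken at the field $h^{z,\varepsilon}$, has $z$ as its first argument, and is integrated in the other ones.

Now let $\varepsilon\to0$. Then $Y_k(\,\cdot\,;h^{z,\varepsilon})\to Y_k(\,\cdot\,;h)$. By~\eqref{eq:Ybound}, the two terms containing $a$ are $O(\varepsilon^{3/4})$ and $O(\varepsilon^{7/4})$. Next, $b=h\cdot(\pa^2\vartheta_\varepsilon)(\cdot-z)$ and
\[
D_zh^{z,\varepsilon}(x)\ =\ \vartheta_\varepsilon(x-z)D_zh(x)+h(x)\frac{(\pa\vartheta_\varepsilon)(x-z)}{x-z}\,.
\]
Both $\pa^2\vartheta_\varepsilon(x)$ and $\pa\vartheta_\varepsilon(x)/x$ have mean zero on circles. By~\eqref{eq:cancel}, the corresponding terms are $O(\varepsilon^{1/4})$. What remains of the inner integral on the right is
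\[
Y_0\sum\nolimits_{r\ge\varepsilon}\int\theta_r(x-z)D_zh(x)\,U_{h^{z,\varepsilon}}(z,x)\,dA(x).
\]
Its terms satisfy the bound~\eqref{eq:Jsmall} uniformly in $\varepsilon$, so it converges boundedly to $Y_0\sum_rJ_r(h;z)$. Dividing by $Y_0$ completes the proof.
\end{proof}

\subsection{Ward identities}
The kernel $D_zh$ is not integrable at infinity, so the region where the field is cut off could contribute to the infinite-volume limit of~\eqref{eq:mBPZ}. We show that it does not. The same argument produces the Ward identities.

\begin{proposition}\label{prop:infinite}
Let $h=1+g$, where $g\in C_0^\infty(\C)$ is real and $\|g\|\le\frac14$. Then~\eqref{eq:mBPZ} holds. Moreover, for each holomorphic polynomial $v$,
\begin{equation}\label{eq:Ward}
\int\Bigl[v\,\pa h\cdot W_h+\tfrac{15}{16}v'\,(hW_h-M)\Bigr]dA\ =\ 0 .
\end{equation}
\end{proposition}

\begin{proof}
The function $Q:=\pa h\cdot W_h$ has compact support, and $P:=hW_h-M$ decays exponentially by Lemma~\ref{lem:local}(iii). With $\vartheta:=\sum_{r\ge1}\theta_r$, set
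\begin{align*}
N(h;z)&:=\sum\nolimits_{r<1}J_r(h;z)+\int\vartheta(x-z)D_zh(x)\,C_h(z,x)\,dA(x),\\
T(z)&:=\int\vartheta(x-z)\biggl[\frac{Q(x)}{x-z}-\frac{15}{16}\cdot\frac{P(x)}{(x-z)^2}\biggr]dA(x).
\end{align*}
Since $\int k_r\,dA=0$, we have $\sum_rJ_r(h;z)=N(h;z)+W_h(z)T(z)$.

\smallskip

\emph{Step 1: removing the cutoff.} Proposition~\ref{prop:finite} applied to $h_R$ gives
\[
\tfrac43\pa^2W_{h_R}=N(h_R;\cdot)+W_{h_R}T_R,\qquad T_R(z):=\int\vartheta(x-z)D_zh_R(x)W_{h_R}(x)\,dA(x).
\]
Let $z$ stay in a compact set. Uniformly in $R$, for large $|x|$ we have $|\nabla h_R(x)|\le K/|x|$, and hence
\[
|D_zh_R(x)|\le K|x|^{-2},\qquad|D_zh_R(x)-D_0h_R(x)|\le K|x|^{-3}.
\]
Recall also~\eqref{eq:Jsmall} and the bounds $C_{h_R}\le K|z-x|^{-1/4}$ and $W_{h_R}\le K$. By dominated convergence, $N(h_R;z)\to N(h;z)$ and $T_R(z)-T_R(0)\to T(z)-T(0)$, both boundedly. For the second limit we use that
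\[
\int\biggl[\frac{\vartheta(x-z)}{(x-z)^2}-\frac{\vartheta(x)}{x^2}\biggr]dA(x)=0,
\]
as one sees by integrating over large discs. Testing the equation against a nonzero function $f\ge0$ and using $W_h>0$, we find that $T_R(0)$ converges. Hence, for some constant $\tau$,
\begin{equation}\label{eq:tau}
\tfrac43\,\pa^2W_h\ =\ N(h;\cdot)+W_h\cdot(T+\tau).
\end{equation}

\emph{Step 2: $N(h;z)$ is exponentially small for large $|z|$.} Let $r\le|z|/4$. On the support of $\theta_r(\cdot-z)$ we then have $D_zh=-\frac{15}{16}(x-z)^{-2}$. By rotation invariance, $W'[k_r(\cdot-z)](z)=0$, so Lemma~\ref{lem:deriv}(i) gives
\[
\int\theta_r(x-z)D_zh(x)\,C_h(z,x)\,dA(x)\ =\ O(r^{-2}e^{-\alpha|z|}).
\]
For $r>|z|/4$ this integral is $O(e^{-\alpha r})$ by~\eqref{eq:decay}. For $r<1$ we also have $\int k_r(\cdot-z)W_h\,dA=O(e^{-\alpha|z|})$, and so $J_r(h;z)=O(r^{-2}e^{-\alpha|z|})$. Combining this with~\eqref{eq:Jsmall} and summing over $r$, we get $N(h;z)=O(e^{-\alpha|z|})$.

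\smallskip

\emph{Step 3: expansion at infinity.} Test~\eqref{eq:tau} against $f(\cdot-z_0)$, where $f\in C_0^\infty(\C)$ is radial with integral one. Since $W_h=M+O(e^{-\alpha|z|})$, $M>0$ and $T$ is bounded,
\[
\int f(z-z_0)\,(T(z)+\tau)\,dA(z)\ =\ O(e^{-\alpha|z_0|}).
\]
On the other hand, expanding the kernels in powers of $x/z$ gives, for each $n$,
\[
T(z)\ =\ -\sum_{j=0}^{n-1}z^{-j-1}\int\Bigl[x^jQ+\tfrac{15}{16}\,jx^{j-1}P\Bigr]dA\ +\ O(|z|^{-n-1}).
\]
Averaging against $f(\cdot-z_0)$ turns $z^{-j-1}$ into $z_0^{-j-1}$. Therefore $\tau$ and all the coefficients of this expansion vanish. These statements are~\eqref{eq:mBPZ} and~\eqref{eq:Ward}, respectively.
\end{proof}

\begin{corollary}\label{cor:Ward}
The following identities hold:
\[
M=15\chi_0,\qquad\sum\nolimits_rW''[x^2,k_r](0)=-\tfrac{13}{45}\chi_0,\qquad W''[x,\overline x](0)=-\chi_2 .
\]
\end{corollary}

\begin{proof}
Put $h=1+sg$ in~\eqref{eq:Ward}. By~\eqref{eq:twoconst}, the function $W_{1+sg}-M$ decays exponentially, uniformly in small complex $s$. We may therefore expand in $s$ under the integral. For $v=x$, the terms of first order give $(-M+\frac{15}{16}(M+\chi_0))\int g\,dA=0$, which is the first identity.

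After polarization, the terms of second order give
\[
\int\Bigl[\mathcal D_vg\cdot W'[k]+\mathcal D_vk\cdot W'[g]+\tfrac{15}{16}v'\,W''[g,k]\Bigr]dA=0
\]for all $g,k\in C_0^\infty(\C)$. We integrate by parts in the first term and use the symmetry of cumulants in the other two. Since $g$ is arbitrary,
\[
\tfrac{15}{16}W''[v',k]\ =\ \bigl(v\,\pa+\tfrac1{16}v'\bigr)W'[k]-W'[\mathcal D_vk].
\]
Both sides are continuous. If $v(0)=v'(0)=0$, then in particular
\begin{equation}\label{eq:Ward2}
\tfrac{15}{16}W''[v',k](0)\ =\ -\int\mathcal D_vk\cdot u\,dA .
\end{equation}
By exponential decay, this identity extends to polynomials $k$ in $x$ and $\overline x$. The choice $v=x^2$, $k=\overline x$ gives the third claim.

For $v=x^3$ we have $\mathcal D_vk_r=x\,\pa\theta_r+\frac{13}{16}\theta_r$. Summing~\eqref{eq:Ward2} over $r$ and using $\sum_r\theta_r=1$, we obtain $\frac{45}{16}\sum_rW''[x^2,k_r](0)=-\frac{13}{16}\chi_0$.
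\end{proof}

\subsection{The second moment}

\begin{proposition}\label{prop:chi2}
One has $\chi_2=32/(675\pi)$.
\end{proposition}

\begin{proof}
We first linearize~\eqref{eq:mBPZ} at $h=1$. Let $g\in C_0^\infty(\C)$ be real, $h=1+sg$, and let $z$ stay in a compact set. By~\eqref{eq:Wprime},
\[
J_r(h;z)=W'_h\bigl[\theta_r(\cdot-z)D_zh\bigr](z)+W_h(z)\int\theta_r(\cdot-z)D_zh\cdot W_h\,dA .
\]
This expression is holomorphic in $s$ near $0$ and is bounded by $K(1+r^{-2})$. For real $s$ it is $O(r^{1/4})$ if $r\le1$ and $O(e^{-\alpha r})$ if $r\ge1$. By~\eqref{eq:twoconst}, the series in~\eqref{eq:mBPZ} converges uniformly for small complex $s$, so it can be differentiated term by term.

The differentiated terms are continuous in $z$, so the resulting equation holds pointwise. At $z=0$ it reads
\begin{multline}\label{eq:linear}
\frac43\,(u*\pa^2g)(0)\ =\ \sum_r\biggl[-\frac{15}{16}W''[g,k_r](0)+\int\theta_r\,D_0g\cdot u\,dA\\
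+\ M\int\Bigl(M\theta_r\,D_0g-\frac{15}{16}k_r\cdot(u*g)\Bigr)dA\biggr].
\end{multline}
By linearity this also holds for complex $g$. We take $g(x)=x^2\omega(x/L)$ and let $L\to\infty$. The left-hand side tends to $\frac83\chi_0$. The three terms on the right are treated one by one.

\smallskip

\emph{First term.} Split $g$ into a piece supported in $B(0,2)$, labeled by $l=1$, and the pieces $g\theta_l$ with dyadic $l\ge2$. Their $C^1$-norms are $O(l^2)$. By Lemma~\ref{lem:deriv}, the contribution of the $l$-th piece to $W''[g,k_r](0)$ is
\[
O\bigl(l^2\min(r^{1/8},r^{-2}e^{-\alpha l})\bigr)\ \ \text{if}\ r\le1,\qquad O\bigl(l^2\min(e^{-\alpha r},e^{-\alpha l})\bigr)\ \ \text{if}\ r\ge1 .
\]
These bounds are summable in $(l,r)$ and do not depend on $L$. By Corollary~\ref{cor:Ward}, the first term tends to $\frac{15}{16}\cdot\frac{13}{45}\chi_0=\frac{13}{48}\chi_0$.

\smallskip

\emph{Second term.} The functions $D_0g$ are uniformly bounded and tend to $2-\frac{15}{16}$. The second term therefore tends to $\frac{17}{16}\chi_0$.

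\smallskip

\emph{Third term.} Integration by parts gives $\int D_0g\,dA=\frac1{16}\int x^{-2}g\,dA$. Since $M=15\chi_0$, the third term equals
\[
\frac{15M}{16}\ \mathrm{p.v.}\!\int\frac{\chi_0\,g-u*g}{x^2}\,dA .
\]
The function $\mathfrak u(x):=\frac1{2\pi}\int_{|w|>|x|}u(w)\log(|w|/|x|)\,dA(w)$ decays exponentially. Because $u$ is radial, $-\Delta\mathfrak u=\chi_0\delta_0-u$, and Fubini's theorem gives $\int\mathfrak u\,dA=\frac14\chi_2$. Hence $\chi_0g-u*g=-4\,\pa\overline\pa G$, where $G:=\mathfrak u*g$. Recall that $\mathrm{p.v.}\,x^{-2}=-\pa(1/x)$ and $\overline\pa(1/x)=\pi\delta_0$. So the principal value equals
\[
-4\int\frac{\overline\pa\,\pa^2G}{x}\,dA\ =\ 4\pi\,\pa^2G(0)\ \longrightarrow\ 8\pi\int\mathfrak u\,dA\ =\ 2\pi\chi_2 .
\]

In the limit, \eqref{eq:linear} becomes
\[
\tfrac83\chi_0\ =\ \tfrac{13}{48}\chi_0+\tfrac{17}{16}\chi_0+\tfrac{15\pi}{8}M\chi_2 .
\]
With $M=15\chi_0>0$, this says that $\frac{225\pi}8\chi_2=\frac43$.
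\end{proof}

\subsection{Proof of Theorem~\ref{thm:loops}}
Let $\mu^{\mathrm{loop}}$ be the Brownian loop measure on unrooted loops, which is conformally invariant~\cite{LW}. For a loop $\ell$, let $t$ be its duration. Let $X,V$ be the barycenter and the variance of $\nu_\ell$, and $X_0,V_0$ those of the occupation measure. Under $\mu^{\mathrm{loop}}$, the triple consisting of $X_0$, $t$ and the centered loop rescaled to duration one has the product law $dA\otimes(2\pi t^2)^{-1}dt\otimes\mathbb P$. Here $\mathbb P$ is the law of the centered Brownian bridge.

Apply the map $\phi_s(x):=x/(1-sx)$ with $s\in\C$ small. Since
\[
\phi_s(x)=x+sx^2+O(|s|^2),\qquad|\phi_s'(x)|^d=1+d\,(sx+\overline{sx})+O(|s|^2),
\]
the derivatives at $s=0$ are
\[
\pa_{\overline s}X=d\cdot V,\qquad\pa_{\overline s}X_0=2V_0,\qquad\pa_{\overline s}\,t=2t\overline{X_0},\qquad\pa_sX_0=X_0^2+3\Sigma .
\]
Here $\Sigma$ is the mean of $(x-X_0)^2$ under the normalized occupation measure.

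Take nonnegative nonzero functions $f_1\in C_0^\infty(\C)$ and $f_2\in C_0^\infty(0,\infty)$, and set
\[
F(\ell):=(X-X_0)\,f_1(X_0)\,f_2(t)\,\omega(\diam(\ell)/L).
\]
This function is supported on a set of finite measure, formed by loops in a bounded region. For small $s$, the integral of $F(\phi_s(\ell))$ with respect to $\mu^{\mathrm{loop}}$ does not depend on $s$. We apply $\pa_{\overline s}$ at $s=0$ and consider the resulting terms.
\begin{itemize}
\item The variation of the last factor contributes $o(1)$ as $L\to\infty$. Indeed, its difference quotients grow at most polynomially in $L$ and vanish on loops of diameter less than $L/2$, while the diameter of a bridge has Gaussian tails.
\item The terms containing $V_0\,\pa f_1$ or $\overline\Sigma\,\overline\pa f_1$ vanish after integration in $X_0$.
\item The terms containing $\overline{X_0}{}^2\,\overline\pa f_1$ or $\overline{X_0}f_1f_2'$ vanish because $X-X_0$ has a rotation-invariant law given $X_0$, $t$ and the diameter.
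\end{itemize}
Only the derivative of $X-X_0$ remains. Letting $L\to\infty$, we obtain $\E[\,d\cdot V-2V_0\,]=0$ for the bridge of duration one. Each of its two coordinates contributes $\frac16-\frac1{12}$ to $\E[V_0]$, so $\E[V_0]=\frac16$ and $d\cdot\E[V]=\frac13$. \qed

\begin{remark}
Penalize each loop by $e^{-\lambda\nu_\ell(\C)}$. By scaling and Theorem~\ref{thm:loops}, the integral of
\[
3\pi d^2\lambda^2\,e^{-\lambda\nu_\ell(\C)}\iint|x-x'|^2\,\nu_\ell(dx)\,\nu_\ell(dx')
\]
over the loops with $X_0$ in a unit square equals $6d\,\E[V]=2$. This is~\eqref{eq:sumrule} with $y=d$ and $\cc=2$, whichever covariant measure is used. The case $d=2$ includes the killed Brownian loops behind massive SLE(2). The case $d=\frac43$ is the perturbation of SLE(8/3) loops by their natural length.
\end{remark}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:polyakov}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
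Given $H>0$, choose $\delta$ so that $H=\delta^2/\mathcal C_\delta$. After rescaling the lattice, $\langle\,\cdot\,\rangle_H$ becomes $\langle\,\cdot\,\rangle_1^\delta$, and
\[
H^2\sum_{x\in\Z^2}|x|^2\langle\sigma_0;\sigma_x\rangle_H\ =\ \delta^2\sum_{x\in\delta\Z^2}|x|^2C_1^\delta(0,x).
\]
By~\eqref{eq:Wprime} and the uniform tail bound~\eqref{eq:CJN}, the right-hand side tends to $\chi_2$. Proposition~\ref{prop:chi2} now gives~\eqref{eq:main}. In the same way, $\delta^2\xi(H)^2\to\chi_2/(4\chi_0)$, while $\delta^{-2}H\langle\sigma_0\rangle_H=W_1^\delta(0)\to M$. The product of these limits is $\frac{15}4\chi_2=8/(45\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polyakov}]
Let $y=\frac{15}8$. Fix $z$, and evaluate $\varphi$ and its derivatives at $z/R$. Put $\lambda:=e^\varphi$. By~\eqref{eq:scaling}, we have $h(z)W_h(z)=\lambda^2W_{h^*}(0)$, where $h^*(x):=h(z+x/\lambda)/h(z)$. Taylor's formula gives
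\[
y^{-1}\log h^*(x)=ax+\overline{ax}+b|x|^2+\mathrm{Re}(b'x^2)+O(R^{-3}|x|^3),\qquad b=\frac{\Delta\varphi}{4\lambda^2R^2}\,,
\]
with $a=O(R^{-1})$ and $b'=O(R^{-2})$.

Let $g:=(h^*-1)\,\omega(\cdot/\log^2R)$, so that $\|g\|=O(R^{-1}\log^2R)$. Lemma~\ref{lem:local}(iii) and Proposition~\ref{prop:analytic} yield
\[
W_{h^*}(0)\ =\ M+W'[g](0)+\tfrac12W''[g,g](0)+o(R^{-2}).
\]
By exponential decay, we may replace $g$ here by its Taylor polynomial of degree two. Only the rotation-invariant terms survive, and so
\[
W_{h^*}(0)=M+(yb+y^2|a|^2)\chi_2+y^2|a|^2\,W''[x,\overline x](0)+o(R^{-2}).
\]
The terms containing $|a|^2$ cancel by Corollary~\ref{cor:Ward}. Therefore
\begin{equation}\label{eq:curv}
hW_h\ =\ Me^{2\varphi}+\tfrac14\,y\chi_2R^{-2}\Delta\varphi+o(R^{-2}).
\end{equation}
The error is uniform in $z$, and remains uniform when $\varphi$ is replaced by $t\varphi$, $t\in[0,1]$.

Now let $h_t:=\exp(yt\varphi(\cdot/R))$. The $t$-derivative of $\log\langle e^{\Phi^\delta(h_t-1)}\rangle_1^\delta$ equals $\delta^2\sum_xy\varphi(x/R)\,h_t(x)W^\delta_{h_t}(x)$. By~\eqref{eq:Wconv}, it converges boundedly to the corresponding integral as $\delta\to0$. We substitute~\eqref{eq:curv} and integrate over $t\in[0,1]$. The result is
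\[
\frac{yM}2R^2\int(e^{2\varphi}-1)\,dA-\frac{y^2\chi_2}8\int|\nabla\varphi|^2dA+o(1),
\]
and $y^2\chi_2=1/(6\pi)$ by Proposition~\ref{prop:chi2}.
\end{proof}

\begin{remark}
The central charge was never an input of the proof: it comes out of the two coefficients $\frac43$ and $\frac1{16}$ in~\eqref{eq:BPZ}. Replace them by $\kappa/4$ and $\mathfrak h=(6-\kappa)/(2\kappa)$, as in the generator of SLE($\kappa$), and put $y=2-2\mathfrak h$. The algebra of Corollary~\ref{cor:Ward} and Proposition~\ref{prop:chi2} then gives
\[
3\pi y^2\chi_2\ =\ 6\mathfrak h\Bigl(\frac\kappa2-\frac43\Bigr)\ =\ \frac{(6-\kappa)(3\kappa-8)}{2\kappa}\,,
\]
which is the central charge of SLE($\kappa$). For $\kappa\ne\frac{16}3$ this computation is only formal. To make it a proof for another model, such as the thermal perturbation of the random-cluster model, one would need substitutes for the estimates of Sections~\ref{sect:prelim} and~\ref{sect:conv}.
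\end{remark}

\end{document}
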